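\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2.5cm,right=2.5cm,top=3cm,bottom=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{corol}{Corollary}
\newtheorem*{conj}{Conjecture}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lem}[prop]{Lemma}

\newcommand{\D}{\overline{\partial}}
\newcommand{\ddc}{i\partial\overline{\partial}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}
\newcommand{\Sym}{\mathrm{Sym}}

\begin{document}

\title{Chern classes of aspherical projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a complex projective manifold of dimension $n$ with contractible universal cover. A conjecture of Liu, Maxim and Wang predicts that $\Omega_X$ is nef, and hence that its Schur classes are non-negative. We prove the prediction for the Schur classes of degree two: $(c_1^2-c_2)\cdot H_1\cdots H_{n-2}\geq 0$ for all nef classes $H_i$, in every dimension and with no assumption on $\pi_1(X)$. For example, aspherical threefolds satisfy $K_X^3\geq 24\,\chi(K_X)$. The proof uses singular metrics with poles along the diagonal, on a covering of $X\times X$. Their polar set is controlled by a rigidity theorem: on a finite étale cover, two homotopic surjective holomorphic maps to $X$ differ by an automorphism.
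\end{abstract}

\section{Introduction}

A manifold is \emph{aspherical} if its universal cover is contractible. The classical projective examples, such as abelian varieties, compact quotients of bounded symmetric domains and Kodaira fibrations, all have nef cotangent bundle. In their work on the Hopf problem, Liu, Maxim and Wang proposed that this positivity is forced by the topology alone.

\begin{conj}[{\cite[Section 6]{LMW}, see also \cite{AMW}}]
An aspherical projective manifold has nef cotangent bundle.
\end{conj}

By Demailly, Peternell and Schneider \cite{DPS}, the Schur classes of a nef vector bundle are non-negative, so the conjecture predicts a series of Chern class inequalities. In degree one, the prediction holds because $X$ contains no rational curve, so that $K_X$ is nef. In degree two, there are two Schur classes, $c_2$ and $c_1^2-c_2$. Miyaoka \cite{Miy2} proved that the first one is non-negative against products of nef divisors whenever $K_X$ is nef.

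The second one, the Segre class, is not controlled by $K_X$, nor by the size of the fundamental group. A double cover of an abelian surface, branched along a smooth ample curve in $|2L|$, has ample canonical bundle and Stein universal cover, and yet $c_1^2=2L^2$ and $c_2=4L^2$. Ramified covers were used by Y.~Wang \cite{Wan} to show that a Stein universal cover does not make $\Omega_X$ nef. Our main result is that asphericity does give the expected sign.

\begin{thm}\label{thmsegre}
Let $X$ be an aspherical projective manifold of dimension $n\geq 2$, and let $H_1,\dots,H_{n-2}$ be nef divisors on $X$. Then
$$
\left(c_1(X)^2-c_2(X)\right)\cdot H_1\cdots H_{n-2}\;\geq\;0 .
$$
\end{thm}

The closest earlier work concerns surfaces. Albanese, Di Cerbo and Lombardi \cite{ADL} prove that the Euler number and the signature of an aspherical surface of general type satisfy $e\geq\frac95|\sigma|$, which amounts to $c_2\leq 3c_1^2$. Di Cerbo and Pardini \cite{DP} discuss what the conjecture would imply for the geography of these surfaces. Theorem \ref{thmsegre} gives bounds of this kind in all dimensions, in the direction opposite to the inequality of Yau \cite{Yau}.

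\begin{corol}\label{corolgeo}
Let $X$ be an aspherical projective manifold of general type, of dimension $n\geq 2$. Then
$$
\frac{n}{2(n+1)}\,K_X^n\;\leq\;c_2(X)\cdot K_X^{n-2}\;\leq\;K_X^n .
$$
In particular, $24\,\chi(K_X)\leq K_X^3\leq 64\,\chi(K_X)$ if $n=3$, and $6\,\chi(K_X)\leq K_X^2\leq 9\,\chi(K_X)$ if $n=2$.
\end{corol}

To prove Theorem \ref{thmsegre}, we view $\Omega_X$ as the conormal bundle of the diagonal $\Delta$, in the covering $W$ of $X\times X$ with fundamental group $\pi_1(\Delta)$. The use of $L^2$ methods on the covering attached to a subvariety comes from the approach of Napier and Ramachandran \cite{NR} to Nori's weak Lefschetz theorem \cite{Nor}. Since $W$ is not compact, a \emph{fixed} line bundle on $W$ carries positively curved singular metrics with poles of arbitrarily high order along $\Delta$. These metrics may have other poles, along compact subvarieties of $W$. Such a subvariety is the same thing as a pair of homotopic maps to $X$; in the example above, the graph of the covering involution is one. We are thus led to the following statement, whose proof takes up most of the paper.

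\begin{thm}\label{thmrigid}
Let $X$ be an aspherical projective manifold, and let $f,g:V\longrightarrow X$ be homotopic surjective holomorphic maps from a compact connected complex manifold. Assume that $f_\ast\pi_1(V)=\pi_1(X)$, as can be arranged by passing to a finite étale cover of $X$. Then $g=a\circ f$ for an automorphism $a$ of $X$.
\end{thm}

Uniqueness theorems for homotopic maps are classical when the target has non-positive curvature (Hartman \cite{Har}), or is covered by a bounded domain (Borel and Narasimhan \cite{BN}). Hwang, Kebekus and Peternell \cite{HKP} treat all non-uniruled targets, but for holomorphic deformations of $f$ only. Theorem \ref{thmrigid} allows any continuous homotopy, and needs no curvature assumption.

We do not prove that $\Omega_X$ is nef, and our argument says nothing about the Schur classes of degree at least three.

\section{Singular metrics on infinite coverings}

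We will use the $L^2$ existence theorem in the following form \cite{Dem}. Let $(N,\omega_0)$ be a Kähler manifold which admits some complete Kähler metric, and let $F$ be a hermitian line bundle with curvature $\geq c\,\omega_0$, $c>0$. Then for $j\geq1$, every $\D$-closed $L^2$ form of type $(\dim N,j)$ with values in $F$ is $\D$ of an $L^2$ form.

\subsection{Weights with compact support}

\begin{prop}\label{propweight}
Let $N$ be a connected infinite covering of a projective manifold, let $\omega_0$ be the pull-back of a Kähler form, and let $V\subset N$ be a compact complex submanifold. There is a constant $C$ such that for any $m\geq 1$, there exists $\psi_m:N\longrightarrow[-\infty,0]$ with the following properties:
\begin{enumerate}
\item $\psi_m$ has compact support, is smooth outside a compact analytic set $\Sigma_m$, and tends to $-\infty$ along $\Sigma_m$;
\item $\ddc\psi_m\geq -C\omega_0$;
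\item $\psi_m\leq 2m\log \mathrm{dist}(\cdot,V)+O(1)$ near $V$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $L$ be the pull-back of a sufficiently positive hermitian line bundle. Let $B=\sum|s_i|^2$, where $(s_i)$ is an orthonormal basis of its holomorphic $L^2$ sections. Since $N$ has bounded geometry, the $L^2$ existence theorem gives $B\geq 2c$ for some constant $c>0$. By Cauchy's estimates, $B$ and $\sum|\nabla s_i|^2$ are bounded on $N$.

Define $B_m$ in the same way, from the closed subspace of sections vanishing to order at least $m$ along $V$. Then $|dB_m|$ is bounded independently of $m$, and $\ddc\log B_m\geq -i\Theta(L)$. As $V$ is compact, this subspace has finite codimension. Thus $B-B_m$ is a finite sum of terms $|s|^2$ with $s$ in $L^2$, and it tends to zero at infinity. In particular $B_m\geq c$ outside a compact set, and $\Sigma_m=\{B_m=0\}$ is compact.

Fix a smooth non-decreasing function $\chi$, equal to $0$ on $[\log c,+\infty)$, with $\chi'=1$ on $(-\infty,\log c-1]$. Set $\psi_m=\chi(\log B_m)$. Then
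$$
\ddc\psi_m=\chi'\,\ddc\log B_m+\chi''\,\frac{i\,\partial B_m\wedge\D B_m}{B_m^2}.
$$
The last term is supported in $\{B_m\geq c/e\}$, so it is bounded independently of $m$.
\end{proof}

The $L^2$ existence theorem applies to these singular weights. Indeed, $(C+1)\omega_0-\ddc\log(1-\psi_m)$ is a complete Kähler metric on $N\setminus\Sigma_m$, and $\D$-equations between locally $L^2$ forms extend across $\Sigma_m$. We obtain the following variant of Nadel's vanishing theorem.

\begin{lem}\label{lemnadel}
Let $(N,\omega_0)$ be a complete Kähler manifold, and let $\psi\leq 0$ satisfy the first two properties of Proposition \ref{propweight}. Let $\cJ$ be the multiplier ideal of $e^{-\psi}$, and let $F$ be a line bundle with curvature $\geq(C+1)\omega_0$. Then
$$
H^j\left(N,K_N\otimes F\otimes\cO_N/\cJ\right)=0\qquad\text{for } j\geq1 .
$$
\end{lem}

\begin{proof}
Let $\mathcal L^j$ be the sheaf of $F$-valued $(\dim N,j)$-forms $u$ such that $u$ and $\D u$ are locally $L^2$. Define $\mathcal L^j_\psi\subset\mathcal L^j$ in the same way, with the weight $e^{-\psi}$. These are fine resolutions of $K_N\otimes F$ and $K_N\otimes F\otimes\cJ$, so their quotient computes the groups in the statement. This quotient has compact support. A class is therefore represented by a compactly supported section $u$ of $\mathcal L^j$, with $\D u$ in $L^2(e^{-\psi})$. Solve $\D v=\D u$ with $v$ in $L^2(e^{-\psi})$. Then $u-v$ is $L^2$ and $\D$-closed, so $u-v=\D w$ with $w$ in $L^2$. Hence the class of $u$ is zero.
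\end{proof}

\subsection{A holomorphic volume form with unitary coefficients}

\textbf{Notation.} From now on, $X$ is an aspherical projective manifold of dimension $n\geq 1$, with universal cover $Y$ and fundamental group $\Gamma$. We fix a Kähler form $\omega_0$ on $X$, and write $\omega_0=d\theta$ on $Y$, with $\theta$ real. By Stokes' formula, $Y$ has no compact subvariety of positive dimension, and $X$ has no rational curve. The group $\Gamma$ is infinite and torsion free.

\medskip

Following Gromov \cite{Gro}, for $t>0$ we let $L_t$ be the trivial hermitian line bundle on $Y$, with the connection $d-it\theta$. It is a holomorphic line bundle with curvature $t\omega_0$. The next lemma is a non-vanishing statement of the type proved by Kollár \cite{Kol} and Takayama \cite{Tak}.

\begin{lem}\label{leminterp}
For any $t>0$, the holomorphic $L^2$ sections of $K_Y\otimes L_t$ take arbitrary values on any finite set $V\subset Y$. In particular, so do the meromorphic functions on $Y$.
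\end{lem}

\begin{proof}
Apply Proposition \ref{propweight} to $V\subset Y$. The sets $\Sigma_m$ are finite. Choose $\varepsilon>0$ with $\varepsilon C\leq t/2$, and then $m$ with $\varepsilon m\geq n$. Take a compactly supported smooth section with the prescribed values, holomorphic near $\Sigma_m$, and correct it by solving $\D$ with the weight $e^{-\varepsilon\psi_m}$. The correction vanishes on $V$.
\end{proof}

\begin{prop}\label{propalpha}
There exist a unitary representation $\pi$ of $\Gamma$ on a Hilbert space $\mathcal H$, and a non-zero holomorphic $n$-form $\alpha$ on $Y$ with values in $\mathcal H$, such that $\gamma^\ast\alpha=\pi(\gamma)\alpha$ for all $\gamma\in\Gamma$.
\end{prop}

\begin{proof}
Let $k_t(x,y)$ be the Bergman kernel of $K_Y\otimes L_t$, written in the given trivialization of $L_t$. It is non-zero by Lemma \ref{leminterp}. For $\gamma\in\Gamma$, write $\gamma^\ast\theta-\theta=du_\gamma$. Then $s\mapsto e^{-itu_\gamma}\gamma^\ast s$ is a unitary operator on holomorphic $L^2$ sections, so
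$$
(\gamma\times\gamma)^\ast k_t(x,y)=e^{it(u_\gamma(x)-u_\gamma(y))}\,k_t(x,y).
$$
Thus $|k_t(x,x)|$ descends to $X$, and we rescale $k_t$ so that its maximum is $1$. By the Cauchy--Schwarz inequality, $|k_t|\leq1$ on $Y\times Y$. The holomorphic structures of the $L_t$ converge locally to the trivial one as $t\to0$. By Montel's theorem, a subsequence of $(k_t)$ converges locally uniformly to a kernel $k$, holomorphic in $x$ and antiholomorphic in $y$. This kernel is non-zero, of positive type, and $\Gamma$-invariant. It is therefore the reproducing kernel of a Hilbert space of holomorphic $n$-forms on which $\Gamma$ acts unitarily. We take for $\mathcal H$ the dual of this space, and for $\alpha$ the evaluation map.
\end{proof}

We fix such a form $\alpha$, and we denote its zero set by $A\subset Y$. This is the preimage of a proper algebraic subset of $X$.

\section{Rigidity of homotopic maps}

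Let $W=(Y\times Y)/\Gamma$, for the diagonal action. This is an infinite covering of $X\times X$, and it contains the diagonal $\Delta\simeq X$ as a compact submanifold. Both on $W$ and on $Y\times Y$, we denote the projections by $p_1,p_2$. Their fibres are copies of $Y$, so they are finite on any compact subvariety of $W$. In particular, such a subvariety has dimension at most $n$.

\medskip

\noindent\textbf{Terminology.} A \emph{correspondence} will be an irreducible closed subvariety $Z\subset Y\times Y$ of dimension $n$, which is finite over both factors, and invariant under a finite index subgroup of $\Gamma$. Equivalently, $Z$ is an irreducible component of the preimage of a compact irreducible subvariety of $W$ of dimension $n$. We write $Z^\nu$ for its normalization.

\medskip

The transpose of a correspondence is a correspondence, and the composite of two correspondences is a finite union of correspondences. The goal of this section is the following result.

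\begin{thm}\label{thmcorr}
Every correspondence is the graph of an automorphism of $Y$. If this automorphism fixes a divisor pointwise, it is the identity.
\end{thm}

\subsection{An invariant Kähler metric}

Rescale $\alpha$ so that $i^{n^2}\langle\alpha\wedge\overline\alpha\rangle=\rho\,\omega_0^n$ has the same mass on $X$ as $\omega_0^n$. The function $\rho$ is smooth, and $\log \rho$ is quasi-plurisubharmonic. For such a density, the degenerate case of Yau's theorem (\cite{Yau}, \cite{Pau}) gives a continuous function $\varphi$ on $X$ such that $\omega=\omega_0+\ddc\varphi$ satisfies
\begin{equation}\label{eqMA}
\omega^n=\rho\,\omega_0^n,\qquad 0\leq\omega\leq C_0\,\omega_0
\end{equation}
for some constant $C_0$, and is a smooth Kähler form on $\{\rho>0\}$.

\begin{prop}\label{propinv}
On the regular part of any correspondence, we have $p_1^\ast\alpha=p_2^\ast\alpha$ and $p_1^\ast\omega=p_2^\ast\omega$.
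\end{prop}

\begin{proof}
Let $Z$ be a correspondence with stabilizer $\Gamma'$. The space $Z/\Gamma'$ is finite over $X$, so it has a projective resolution $Z'$. Since $Y$ is contractible, there is a smooth $\Gamma$-equivariant homotopy between $p_1,p_2:Y\times Y\longrightarrow Y$. The homotopy formula shows that $\beta=p_1^\ast\alpha-p_2^\ast\alpha$ is exact on $Z'$, as a form with values in the flat unitary bundle defined by $\pi$. By Stokes' formula, $\int_{Z'}\langle\beta\wedge\overline\beta\rangle=0$. As $\beta$ has type $(n,0)$, it vanishes.

Now $p_1^\ast\omega$ and $p_2^\ast\omega$ are closed positive currents on $Z'$ with bounded potentials. They lie in the same big cohomology class, because $p_1$ and $p_2$ are homotopic. They have the same Monge--Ampère measure, by the first part and \eqref{eqMA}. A current of full mass in a big class is determined by this measure \cite[Theorem A]{BEGZ}, so they are equal.
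\end{proof}

\subsection{Inertia groups}

We now arrange the branches of all correspondences into a homogeneous space. Let $M$ be the field of meromorphic functions on $Y$, and let $\overline M$ be an algebraic closure. Each finite extension $M\subset E\subset\overline M$ is the function field of a normal finite cover $Y_E\longrightarrow Y$ of degree $[E:M]$. Let
$$
q:\widehat Y=\varprojlim Y_E\longrightarrow Y .
$$
The group $K=\mathrm{Gal}(\overline M/M)$ acts on $\widehat Y$, transitively on each fibre of $q$. By Lemma \ref{leminterp}, the normalization of any correspondence, with either projection, is isomorphic to some $Y_E$.

A \emph{branch} is a map $z:\widehat Y\longrightarrow Y$, induced by a holomorphic map on some $Y_E$, such that $(q,z)(\widehat Y)$ is a correspondence. Let $\cB$ be the set of branches. The branches of a given correspondence form a finite $K$-orbit. Let $G$ be the set of automorphisms $g$ of the pro-analytic space $\widehat Y$ such that $q\circ g\in\cB$. It is a group, since correspondences can be transposed and composed. It acts on $\cB$ on the right by composition, and the stabilizer of $q$ is $K$. This action is transitive: for $z\in\cB$, the field $\overline M$ is also an algebraic closure of $z^\ast M$, so that $z^\ast$ extends to an automorphism of $\overline M$. Finally, each $\gamma\in\Gamma$ has lifts to $\widehat Y$, and these lifts normalize $G$.

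A \emph{divisor} of $\widehat Y$ is the limit $v$ of a compatible family of prime divisors of the $Y_E$. Those lying over a given prime divisor $D=q(v)$ of $Y$ form one $K$-orbit. Let $I_v\subset G$ be the subgroup fixing $v$ pointwise. Then $I_v\cap K$ is the usual inertia group, and
\begin{equation}\label{eqcluster}
C_v:=\{z\in\cB\;;\;z=q\text{ on }v\}\;=\;q\cdot I_v .
\end{equation}
Indeed, assume that $q\circ g=q$ on $v$. For each Galois extension $E$, the projections to $Y_E$ of $g|_v$ and of $\mathrm{id}_v$ differ by an element of $\mathrm{Gal}(E/M)$, because $v$ is irreducible. By compactness, $g$ agrees on $v$ with some $k\in K$. Then $k^{-1}g\in I_v$ and $q\circ g=q\circ k^{-1}g$.

The correspondences containing the diagonal of $D\times D$ are exactly those which have a branch in $C_v$. The next proposition shows that $C_v$ is trivial as soon as it is finite in a suitable sense.

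\begin{prop}\label{propdicman}
Let $\cV$ be a set of divisors of $\widehat Y$, invariant under $G$ and under the lifts of $\Gamma$. Assume that for all $v\in\cV$, the set $C_v$ is finite, and equals $\{q\}$ if $q(v)\not\subset A$. Then for all $v\in\cV$, the group $I_v$ acts trivially on $\cB$. In particular $C_v=\{q\}$, and for any branch $z$ of a correspondence $Z$, both projections $Z^\nu\longrightarrow Y$ are unramified at the general point of the image of $v$.
\end{prop}

\begin{proof}
Let $T=\bigcup_{v\in\cV}I_v$. This set is invariant under conjugation, so it generates a normal subgroup $N\subset G$. There are finitely many $\Gamma$-orbits of prime divisors contained in $A$, and each correspondence has a finite $\Gamma$-orbit. Hence $Q=q\cdot T$ is finite, by \eqref{eqcluster}. By transitivity, $z\cdot T$ is finite for all $z\in\cB$.

\medskip
\emph{Step 1: the orbit $q\cdot N$ is finite.} We adapt the proof of Dicman's lemma \cite[14.5.7]{Rob}. The elements of $T$ induce only finitely many maps $Q\longrightarrow\cB$, say $r$. Let $\ell=|Q|$, and consider a word in $T$ of length greater than $r(\ell-1)$. Some $\ell$ of its letters $s_1,\dots,s_\ell$ induce the same map on $Q$. Using the relation $ts=s(s^{-1}ts)$, we move them to the front of the word, without changing its length or its value. All the powers of $s_1$ belong to $T$, so $q\cdot s_1^i\in Q$ for every $i$. It follows that $q\cdot s_1\cdots s_i=q\cdot s_1^i$ for $i\leq\ell$, and that this equals $q$ for some $1\leq i\leq\ell$. These $i$ letters can be deleted without changing the image of $q$. Thus every element of $q\cdot N$ is reached by a word of length at most $r(\ell-1)$, and $q\cdot N$ is finite.

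\medskip
\emph{Step 2: the orbit $q\cdot N$ is a point.} Let $d=|q\cdot N|$. As $K$ permutes $q\cdot N$, the formula
$$
\Phi(q(y))=\sum_{z\in q\cdot N}[z(y)],\qquad y\in\widehat Y,
$$
defines a holomorphic map $\Phi:Y\longrightarrow\Sym^dY$. It is $\Gamma$-equivariant, because the lifts of $\Gamma$ normalize $N$. Since $\Gamma$ is torsion free, it acts freely and properly on $\Sym^dY$. We obtain maps
$$
X\overset{\phi}{\longrightarrow}(\Sym^dY)/\Gamma\longrightarrow X,
$$
where the second one is a continuous classifying map for this $\Gamma$-covering. Their composite classifies $Y\longrightarrow X$, so it is homotopic to the identity.

The map $\phi$ is finite onto its image. We have $\Phi(z(y))=\Phi(q(y))$ for all $z\in q\cdot N$. For general $y$, these $d$ points $z(y)$ are distinct. Their images in $X$ are distinct too, since $\Phi(q(y))$ has trivial stabilizer. Hence $\deg\phi\geq d$. But the fundamental class $[X]\in H_{2n}(X,\mathbb Z)$ is the image of $\phi_\ast[X]=\deg\phi\cdot[\phi(X)]$, and it is not divisible. So $d=1$.

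\medskip
The normal subgroup $N$ fixes $q$, so it fixes every branch $z$. In particular $z$ is invariant under $I_v\cap K$, which means that $p_1:Z^\nu\longrightarrow Y$ is unramified along the image of $v$. For $p_2$, write $z=q\circ g$, and apply this to the branch $q\circ g^{-1}$ and the divisor $g(v)$.
\end{proof}

\subsection{Local study along a divisor}

To check the hypotheses of Proposition \ref{propdicman}, we combine the invariance of $\alpha$ and $\omega$ with the argument of H.~Cartan's uniqueness theorem.

\begin{lem}\label{lemlocal}
Let $v$ be a divisor of $\widehat Y$, and let $b$ be the vanishing order of $\alpha$ along $D=q(v)$. Assume one of the following:
\begin{enumerate}
\item[(i)] $D\not\subset A$;
\item[(ii)] for every correspondence $Z$, the projections $Z^\nu\longrightarrow Y$ are étale over $Y\setminus A$, and $p_1^{-1}(A)=p_2^{-1}(A)$.
\end{enumerate}
Then $|C_v|\leq b+1$.
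\end{lem}

\begin{proof}
Consider finitely many elements of $C_v$, defined on a common cover $Y_E$. Let $o$ be a general point of the image of $v$ in $Y_E$. Choose coordinates $(u,w)\in\mathbb C\times\mathbb C^{n-1}$ on a polydisk $P$ centred at $q(o)$, with $D\cap P=\{u=0\}$ and $A\cap P\subset D$. After shrinking $P$, we may assume that $o$ is the centre of a polydisk $P'\subset Y_E$, which maps onto $P$ by $q(\zeta,w)=(\zeta^e,w)$. Write $\alpha=u^b\beta(u,w)\,du\wedge dw$, with $\beta(0,0)\neq0$.

Each of our branches has the form
$$
z(\zeta,w)=\left(c(w)\,\zeta^{e'}+O(\zeta^{e'+1}),\;w+O(\zeta)\right),\qquad c\not\equiv0 .
$$
Comparing the leading terms in $z^\ast\alpha=q^\ast\alpha$, we find $e'=e$ and $c^{\,b+1}=1$. It is thus enough to show that two branches $z_1,z_2$ with the same constant $c$ are equal.

Taking $e$-th roots, we write $z_j=q\circ h_j$, where $h_1,h_2$ are germs of automorphisms of $(P',o)$ whose first components have the same leading coefficient. The germ $h=h_1\circ h_2^{-1}$ satisfies
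$$
h(\zeta,w)=\left(\zeta+O(\zeta^2),\;w+O(\zeta)\right).
$$
For each $k\geq1$, the image of $(q,q\circ h^k)$ lies in a composite of correspondences, hence in a correspondence. We claim that the iterates $h^k$ are defined and uniformly bounded on a fixed neighbourhood of $o$. This will prove the lemma. Indeed, the unipotent map $dh_o$ then has bounded powers, so it is the identity. The lowest non-linear term of $h^k$ is then $k$ times that of $h$, so it vanishes, and $h=\mathrm{id}$.

\medskip
\emph{Case (i).} The form $\omega$ is Kähler near $q(o)$, and $h$ preserves $q^\ast\omega$ by Proposition \ref{propinv}. For small $\varepsilon$, the points that can be joined to $o$ by a path of $q^\ast\omega$-length less than $\varepsilon$ form a neighbourhood of $o$, relatively compact in the domain of $h$. It is mapped into itself by $h$, which proves the claim.

\medskip
\emph{Case (ii).} We may assume that $D\subset A$. The germ $f_k=q\circ h^k$ extends to $P'\setminus\{\zeta=0\}$, because correspondences are étale over $P\setminus D$, and there is no monodromy along a small loop near $o$. By finiteness of $p_1$, it extends to a holomorphic map $f_k:P'\longrightarrow Y$. We have $f_k(0,w)=(0,w)$, $f_k^{-1}(A)=\{\zeta=0\}$, and $f_k^\ast\omega=q^\ast\omega$.

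For $x\in Y\setminus A$, let $\delta(x)$ be the infimum of the $\omega$-lengths of the paths in $Y\setminus A$ which start at $x$ and converge to a point of $A$. This function is continuous, positive and $\Gamma$-invariant. By \eqref{eqMA}, it tends to zero along $A$. Hence $\omega$ is uniformly equivalent to $\omega_0$ on each set $\{\delta\geq\varepsilon\}$. By (ii), the two projections of a correspondence are finite isometric coverings over $Y\setminus A$, so $\delta\circ f_k=\delta\circ q$.

Fix a small $r>0$, and let $|w|\leq r$. By the previous paragraph, the boundaries of the disks $f_k(\cdot,w):\{|\zeta|\leq r\}\longrightarrow Y$ have $\omega_0$-length bounded independently of $k$ and $w$. After translation by $\Gamma$, these boundaries lie in a fixed compact set. As $\omega_0=d\theta$, the disks have bounded area. It follows that $\partial f_k/\partial\zeta$ is uniformly bounded for $|\zeta|\leq r/2$. Otherwise, Brody's reparametrization would give a non-constant map $\mathbb C\longrightarrow X$ of finite area, and hence a rational curve in $X$.

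Consequently, all the $f_k$ map a fixed polydisk around $o$ into $P$. On this polydisk, the first coordinate of $f_k$ is $\zeta^e$ times a unit. Taking its $e$-th root shows that $h^k$ extends to this polydisk, with values in $P'$.
\end{proof}

\subsection{Correspondences are graphs}

\begin{proof}[Proof of Theorem \ref{thmcorr}]
We apply Proposition \ref{propdicman} twice.

Let $\cV_0$ be the set of divisors $v$ with $q(v)\not\subset A$, and let $\cV_1=G\cdot\cV_0$. For $v\in\cV_0$, Lemma \ref{lemlocal}(i) gives $C_v=\{q\}$, that is, $I_v\subset K$. So for $v\in\cV_1$, the group $I_v$ is contained in a conjugate of $K$. Since $K$ has finite orbits in $\cB$, the set $C_v=q\cdot I_v$ is finite. Proposition \ref{propdicman} therefore applies to $\cV_1$.

It follows that for every correspondence $Z$, the map $p_1:Z^\nu\longrightarrow Y$ is unramified in codimension one over $Y\setminus A$. By purity of the branch locus, it is étale over $Y\setminus A$. If $\xi\in Z^\nu$ and $p_1(\xi)\notin A$, then $Z^\nu$ is smooth at $\xi$, and $p_2^\ast\alpha=p_1^\ast\alpha$ does not vanish at $\xi$. Thus $p_2(\xi)\notin A$. The same holds for the transpose of $Z$, so hypothesis (ii) of Lemma \ref{lemlocal} is satisfied.

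By that lemma, $C_v$ is finite for every $v$, and Proposition \ref{propdicman} applies to the set of all divisors. Hence both projections $Z^\nu\longrightarrow Y$ are étale, again by purity. They are isomorphisms because $Y$ is simply connected. The last assertion of the theorem is the equality $C_v=\{q\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmrigid}]
Since $f$ and $g$ are homotopic, they have lifts $\widetilde f,\widetilde g:\widetilde V\longrightarrow Y$ which are equivariant for the same surjection $\pi_1(V)\longrightarrow\Gamma$. The pair $(\widetilde f,\widetilde g)$ descends to a holomorphic map $V\longrightarrow W$. Its image is compact, irreducible, and dominates $X$, so it has dimension $n$. Hence $(\widetilde f,\widetilde g)$ takes its values in a correspondence, and $\widetilde g=a\circ\widetilde f$ for some $a\in\mathrm{Aut}(Y)$. As $\widetilde f$ is surjective, $a$ commutes with $\Gamma$, and so descends to $X$.
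\end{proof}

\section{Positivity of the second Segre class}

\subsection{Thickenings of the diagonal}

Assume that $n\geq2$, and let $H_1,\dots,H_{n-2},H$ be ample divisors on $X$. Since $X$ is not uniruled, Miyaoka's generic semipositivity theorem \cite{Miy1} applies: after replacing these divisors by large, very ample multiples, $\Omega_X$ is nef on a very general complete intersection curve of members of $|H_1|,\dots,|H_{n-2}|,|H|$. We fix such multiples.

Endow $W$ with the form $p_1^\ast\omega_0+p_2^\ast\omega_0$, and let $C$ be the constant given by Proposition \ref{propweight} for $\Delta\subset W$. We fix a line bundle $L$ on $X$ with curvature at least $(C+1)\omega_0$. It is essential that $L$ does not depend on the integer $m$ below.

Let $S\subset X$ be a smooth complete intersection of members of $|H_1|,\dots,|H_{n-2}|$, with $S=X$ if $n=2$. The manifold $W_S=p_1^{-1}(S)$ is a covering of $S\times X$. It contains $\Delta_S=\Delta\cap W_S\simeq S$, whose ideal sheaf we denote by $\cI$. Set $F=K_{W_S}\otimes p_1^\ast L\otimes p_2^\ast L$. The conormal bundle of $\Delta_S$ is $\Omega_X|_S$, so that
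\begin{equation}\label{eqgraded}
F\otimes\cI^j/\cI^{j+1}\;\simeq\;K_S\otimes\left(\Sym^j\Omega_X\otimes K_X\otimes L^{2}\right)\big|_S .
\end{equation}

\begin{prop}\label{propH1}
For any $m\geq1$ and very general $S$, we have $H^1(W_S,F\otimes\cO/\cI^m)=0$.
\end{prop}

\begin{proof}
For a coherent sheaf $\mathcal F$ on $W_S$, we write $\mathbf H^j(\mathcal F)=H^j(W_S,F\otimes\mathcal F)$. All the sheaves whose cohomology we take have compact support, and $\mathbf H^j$ vanishes when $j$ exceeds the dimension of this support.

Let $\psi=\psi_{m+n}$ be the weight on $W$ given by Proposition \ref{propweight}, and let $\Sigma$ be its polar set. It is compact, hence finite over $X$. By Theorem \ref{thmcorr}, its $n$-dimensional components other than $\Delta$ meet $\Delta$ in dimension at most $n-2$. For general $S$, we can therefore write
$$
\Sigma\cap W_S=\Delta_S\cup\Sigma'\cup\Sigma'',
$$
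where $\Sigma'$ is a finite union of surfaces, $\Delta_S\cap\Sigma'$ is \emph{finite}, and $\dim\Sigma''\leq1$.

Let $\cJ$ be the multiplier ideal of $e^{-\psi}$ on $W_S$. Since $\Delta_S$ has codimension $n$, we have $\cJ\subset\cI^m$. By Lemma \ref{lemnadel},
\begin{equation}\label{eqvan}
\mathbf H^1(\cO/\cJ)=\mathbf H^2(\cO/\cJ)=0 .
\end{equation}

We first remove the components other than $\Delta_S$. Set $\cJ_1=\cJ+\cI^k$ and $\cJ_2=\cJ+\cI_{\Sigma'}^k$. For $k\geq m$ large enough, $\cJ_1=\cJ$ at the general point of $\Delta_S$, and $\cJ_2=\cJ$ at the general points of $\Sigma'$. The natural map
$$
\cJ_1/\cJ\longrightarrow\cO/\cJ_2
$$
then has its kernel supported in dimension at most one, and its cokernel supported on the finite set $\Delta_S\cap\Sigma'$. So it induces an isomorphism on $\mathbf H^2$. Now $\mathbf H^2(\cO/\cJ_2)$ is a quotient of $\mathbf H^2(\cO/\cJ)=0$. Hence $\mathbf H^2(\cJ_1/\cJ)=0$, and \eqref{eqvan} gives $\mathbf H^1(\cO/\cJ_1)=0$.

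Next, by \eqref{eqgraded} and Serre duality, $\mathbf H^2(\cI^j/\cI^{j+1})$ is dual to
$$
H^0\left(S,(\Sym^j\Omega_X\otimes K_X\otimes L^2)^\ast|_S\right).
$$
This space is zero for all $j\geq 0$, because $\Sym^j\Omega_X\otimes K_X\otimes L^2$ is ample on a very general curve cut on $S$ by $|H|$. By induction, $\mathbf H^2(\cI^m/\cI^k)=0$. The sheaf $\cI^m/\cJ_1$ is a quotient of $\cI^m/\cI^k$, so $\mathbf H^2(\cI^m/\cJ_1)=0$ as well. We conclude with the exact sequence
\[
\mathbf H^1(\cO/\cJ_1)\longrightarrow\mathbf H^1(\cO/\cI^m)\longrightarrow\mathbf H^2(\cI^m/\cJ_1).\qedhere
\]
\end{proof}

\subsection{Chern class inequalities}

\begin{proof}[Proof of Theorem \ref{thmsegre}]
By continuity and homogeneity, we may assume that the $H_i$ are as in the previous subsection. By \eqref{eqgraded}, the Euler characteristic
$$
\chi_m=\chi\left(W_S,F\otimes\cO/\cI^m\right)=\sum_{j=0}^{m-1}\chi\left(S,K_S\otimes(\Sym^j\Omega_X\otimes K_X\otimes L^2)|_S\right)
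$$
does not depend on the choice of the smooth complete intersection $S$. Proposition \ref{propH1} shows that $\chi_m=h^0+h^2\geq0$ for all $m$.

On the other hand, the projectivization of $\Omega_X|_S$ has dimension $n+1$, and the top self-intersection of its tautological bundle is $s=(c_1(X)^2-c_2(X))\cdot S$. By Riemann--Roch, the $j$-th term of the sum is $s\,j^{n+1}/(n+1)!+O(j^n)$. Hence
$$
\chi_m=\frac{s}{(n+2)!}\,m^{n+2}+O(m^{n+1}),
$$
and $s\geq0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corolgeo}]
As $X$ is of general type and contains no rational curve, $K_X$ is ample. The lower bound on $c_2(X)\cdot K_X^{n-2}$ is Yau's inequality, which follows from the existence of a Kähler--Einstein metric \cite{Yau}. The upper bound is Theorem \ref{thmsegre} with $H_i=K_X$. The last assertions follow from the formulas $24\,\chi(K_X)=K_X\cdot c_2(X)$ for $n=3$, and $12\,\chi(K_X)=K_X^2+c_2(X)$ for $n=2$.
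\end{proof}

\begin{thebibliography}{BEGZ10}

\bibitem[ADL23]{ADL} M. Albanese, L. F. Di Cerbo and L. Lombardi, \emph{Aspherical complex surfaces, the Singer conjecture, and Gromov--Lück inequality $\chi\geq|\sigma|$}, arXiv:2311.10226.

\bibitem[AMW23]{AMW} D. Arapura, L. Maxim and B. Wang, \emph{Hodge-theoretic variants of the Hopf and Singer conjectures}, arXiv:2310.14131.

\bibitem[BN67]{BN} A. Borel and R. Narasimhan, \emph{Uniqueness conditions for certain holomorphic mappings}, Invent. Math. \textbf{2} (1967).

\bibitem[BEGZ10]{BEGZ} S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{Monge--Ampère equations in big cohomology classes}, Acta Math. \textbf{205} (2010).

\bibitem[Dem82]{Dem} J.-P. Demailly, \emph{Estimations $L^2$ pour l'opérateur $\D$ d'un fibré vectoriel holomorphe semi-positif au-dessus d'une variété kählérienne complète}, Ann. Sci. École Norm. Sup. \textbf{15} (1982).

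\bibitem[DPS94]{DPS} J.-P. Demailly, T. Peternell and M. Schneider, \emph{Compact complex manifolds with numerically effective tangent bundles}, J. Algebraic Geom. \textbf{3} (1994).

\bibitem[DP23]{DP} L. F. Di Cerbo and R. Pardini, \emph{On the Hopf problem and a conjecture of Liu--Maxim--Wang}, arXiv:2310.03129.

\bibitem[Gro91]{Gro} M. Gromov, \emph{Kähler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. \textbf{33} (1991).

\bibitem[Har67]{Har} P. Hartman, \emph{On homotopic harmonic maps}, Canad. J. Math. \textbf{19} (1967).

\bibitem[HKP06]{HKP} J.-M. Hwang, S. Kebekus and T. Peternell, \emph{Holomorphic maps onto varieties of non-negative Kodaira dimension}, J. Algebraic Geom. \textbf{15} (2006).

\bibitem[Kol95]{Kol} J. Kollár, \emph{Shafarevich maps and automorphic forms}, Princeton University Press, 1995.

\bibitem[LMW21]{LMW} Y. Liu, L. Maxim and B. Wang, \emph{Aspherical manifolds, Mellin transformation and a question of Bobadilla--Kollár}, J. reine angew. Math. \textbf{781} (2021).

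\bibitem[Miy87a]{Miy1} Y. Miyaoka, \emph{Deformations of a morphism along a foliation and applications}, Proc. Sympos. Pure Math. \textbf{46} (1987).

\bibitem[Miy87b]{Miy2} Y. Miyaoka, \emph{The Chern classes and Kodaira dimension of a minimal variety}, Adv. Stud. Pure Math. \textbf{10} (1987).

\bibitem[NR98]{NR} T. Napier and M. Ramachandran, \emph{The $L^2$ $\D$-method, weak Lefschetz theorems, and the topology of Kähler manifolds}, J. Amer. Math. Soc. \textbf{11} (1998).

\bibitem[Nor83]{Nor} M. V. Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. École Norm. Sup. \textbf{16} (1983).

\bibitem[Pau08]{Pau} M. P\u{a}un, \emph{Regularity properties of the degenerate Monge--Ampère equations on compact Kähler manifolds}, Chin. Ann. Math. Ser. B \textbf{29} (2008).

\bibitem[Rob96]{Rob} D. J. S. Robinson, \emph{A course in the theory of groups}, second edition, Springer, 1996.

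\bibitem[Tak99]{Tak} S. Takayama, \emph{Non-vanishing theorems on an algebraic variety with large fundamental group}, J. Algebraic Geom. \textbf{8} (1999).

\bibitem[Wan22]{Wan} Y. Wang, \emph{Ramified cover of varieties with nef cotangent bundle}, arXiv:2202.11165.

\bibitem[Yau78]{Yau} S.-T. Yau, \emph{On the Ricci curvature of a compact Kähler manifold and the complex Monge--Ampère equation, I}, Comm. Pure Appl. Math. \textbf{31} (1978).

\end{thebibliography}

\end{document}
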